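\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\A{{\mathbb A}}
\newcommand\Qbar{\overline{\mathbb Q}}
\newcommand\cP{\mathcal{P}}
\newcommand\cN{\mathcal{N}}
\newcommand\cR{\mathcal{R}}
\newcommand\eps{\varepsilon}
\newcommand\del{\partial}
\newcommand\hcrit{h_{\mathrm{crit}}}
\newcommand\Xreg{X_{\mathrm{reg}}}
\renewcommand\Re{\operatorname{Re}}

\begin{document}

\title[Special families of polynomials]{Twisting and the classification of special families of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the algebraic families of complex polynomials in which the postcritically finite maps are Zariski dense. A family of dimension $r$ has this property if and only if at most $r$ of its critical points are dynamically independent. This is the dynamical Andr\'e--Oort conjecture of Baker and DeMarco for polynomials, in every degree and every dimension; it was known for curves. The same conclusion holds for families containing a dense set of maps of arbitrarily small critical height. The main step is to show that such a family is tangent to the twisting deformation of the basin of infinity.
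\end{abstract}


\maketitle

\section{Introduction}

A complex polynomial is {\em postcritically finite} if each of its critical points has a finite orbit. Our aim is to describe the Zariski closure of an arbitrary set of such maps.

Fix a degree $d\geq 2$, and let $\cP_d\simeq\C^{d-1}$ be the parameter space of monic and centered polynomials with marked critical points (\S\ref{parameter}). It is a finite branched cover of the moduli space. Throughout, $X\subset\cP_d$ is an irreducible closed algebraic subvariety of dimension $r\geq1$. We may regard the family over $X$ as a single polynomial $f$ over the field $K=\C(X)$, with critical points $c_1,\ldots,c_{d-1}\in K$. A collection $(c_i)_{i\in J}$ is {\em dependent} on $X$ if its orbit under $(f,\ldots,f)$ is not Zariski dense in $\A^J_K$, and {\em independent} otherwise. A single critical point is dependent exactly when it is preperiodic on all of $X$. Our main result is:

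\begin{theorem}\label{main1}
The following are equivalent.
\begin{enumerate}
\item The postcritically finite polynomials are Zariski dense in $X$.
\item $X$ is defined over $\Qbar$, and for every $\eps>0$ the points of $X(\Qbar)$ of critical height less than $\eps$ are Zariski dense.
\item Any $r+1$ critical points are dependent on $X$.
\item There are $r$ independent critical points such that every other critical point is preperiodic on $X$ or forms a dependent pair with one of them.
\end{enumerate}
\end{theorem}

\noindent
We call $X$ {\em special} if these conditions hold. It follows that the postcritically finite maps in any subvariety of $\cP_d$ lie, with finitely many exceptions, in finitely many special subvarieties of it.

The link between the arithmetic condition (2) and the algebraic condition (3) is a quasiconformal deformation. Let $G_i$ be the escape rate of $c_i$. Where it is positive, it is locally the real part of a holomorphic function $w_i$, the position of $c_i$ in the flat coordinate on the basin of infinity. Twisting the basin moves the point $(w_i)$ in the direction $\sqrt{-1}\,(G_i)$. We say that $X$ is {\em tangent to twisting} if, for any $r+1$ distinct indices $i_0,\ldots,i_r$, the form
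\begin{equation}\label{Theta}
\Theta=\sum_{j=0}^r(-1)^j\,G_{i_j}\;\del G_{i_0}\wedge\cdots\wedge\widehat{\del G_{i_j}}\wedge\cdots\wedge\del G_{i_r}
\end{equation}
vanishes at every smooth point of $X$ where these critical points all escape. Where $(w_{i_0},\ldots,w_{i_r})$ is an immersion on $X$, this says that the twisting direction is tangent to the image.

\begin{theorem}\label{main2}
Every special subvariety is tangent to twisting. Conversely, a subvariety which is tangent to twisting and meets the shift locus is special.
\end{theorem}

\noindent
Here the {\em shift locus} is the set of polynomials all of whose critical points escape.

\bigskip\noindent{\bf Motivation and context.}
The equivalence of (1) and (3) was conjectured by Baker and DeMarco \cite[Conjecture 1.10]{BD}, for families of rational maps, by analogy with the Andr\'e--Oort conjecture; see also \cite{De:ICM}. After a base change and a conjugation, any algebraic family of polynomials is pulled back from a subvariety of $\cP_d$. So Theorem \ref{main1} settles the conjecture for all families of polynomials. Our method needs a basin of infinity, and we prove nothing about general rational maps.

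DeMarco showed that (3) implies (1) \cite{De}. The converse has been proved for curves: for certain rational curves in \cite{BD}, for cubic polynomials by Favre and Gauthier \cite{FG:cubic} and by Ghioca and Ye \cite{GY}, for polynomials of any degree by Favre and Gauthier \cite{FG:book}, and for rational maps by Ji and Xie \cite{JX}. With several parameters, there are results on constant marked points in particular families \cite{GHT, GHN}, and recent uniform and generic results on the related dynamical Manin--Mumford problem \cite{GT, JY}. We know of no earlier proof of the conjecture in any dimension $1<r<d-1$. The first such case is that of surfaces of quartic polynomials.

On a curve, arithmetic equidistribution shows that two escape rates have proportional Laplacians, and one can then compare the functions themselves. For $r>1$ it gives only a proportionality between mixed Monge--Amp\`ere measures. These live on the connectedness locus, and they do not directly relate the escape rates anywhere else.

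We work instead where the critical points escape, following the viewpoint of DeMarco and Pilgrim \cite{DP}. Building on \cite{BH} and \cite{McS}, they describe a basin of infinity by its critical escape rates together with angular gluing data. The basins with given escape rates and combinatorics form a compact bundle over a torus, whose leaves are the orbits of twisting, and in the shift locus each leaf closes up along a lattice of twist periods. They use this structure to count conjugacy classes. We show that condition (2) forces the same structure on $X$. The twist periods then become the exponents in a multiplicative relation among B\"ottcher coordinates.

Several other ideas are borrowed. The linearity argument in Lemma \ref{linear} is a version of an observation of Kontsevich on invariant complex submanifolds of spaces of translation surfaces; see \cite{Mo}. Relations between two B\"ottcher coordinates are central in \cite{BD} and \cite{FG:book}. Mahler's method was applied to values of B\"ottcher coordinates over number fields in \cite{BB} and \cite{Ng}, and Section \ref{sec:mahler} adapts it to a function field. The rescaling in Section \ref{sec:escape} goes back to \cite{Tan} and \cite{BE}, and it is used in \cite{FG:book} to rule out smooth bifurcation loci on curves.

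\bigskip\noindent{\bf Structure of the article.}
There are four parts.

\medskip\noindent
{\bf Part I. Escape rates and critical orbits.} Section \ref{sec:setup} fixes notation and collects background.

\medskip\noindent
{\bf Part II. From small heights to twisting.} In Section \ref{sec:tangent} we map $X$ to $\A^{r+1}$ by the $n$-th iterates of $r+1$ critical points. Under condition (2) the image is a hypersurface of small height, so its Ronkin function is nearly homogeneous. Letting $n\to\infty$ gives $\Theta=0$.

\medskip\noindent
{\bf Part III. From twisting to orbit relations.} In Section \ref{sec:periods} we integrate the equation $\Theta=0$ to a multiplicative relation. In Section \ref{sec:mahler} we make that relation algebraic.

\medskip\noindent
{\bf Part IV. Simultaneous escape and the classification.} Parts II and III concern critical points which escape together. Section \ref{sec:escape} shows that enough of them do. Section \ref{sec:proofs} contains the proofs of the main theorems and an example.

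\bigskip\bigskip
\begin{center}\textsc{{\bf I. Escape rates and critical orbits}}\end{center}
\nopagebreak

\section{Critically marked polynomials}\label{sec:setup}

In this section we recall the basic estimates on escape rates and the structure of orbit closures.

\subsection{The parameter space}\label{parameter}
Let $\cP_d$ be the space of $t=(c_1,\ldots,c_{d-1},b)\in\C^d$ with $\sum c_i=0$, and set
$$f_t(z)=b^d+d\int_0^z\prod_{i=1}^{d-1}(s-c_i)\,ds.$$
This polynomial is monic and centered in $z$, and homogeneous of degree $d$ in $(t,z)$. Write $\|t\|$ for the maximum norm, and put
$$G_t(z)=\lim_{n\to\infty}d^{-n}\log^+|f_t^n(z)|,\qquad G_i(t)=G_t(c_i),\qquad M(t)=\max_iG_i(t).$$
The function $G_t(z)$ is continuous and plurisubharmonic in $(t,z)$, and pluriharmonic where it is positive. The definitions also make sense over $\C_p$. The following estimates are standard \cite{BH, In}.

\begin{lemma}\label{growth}
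Over $\C$ and over each $\C_p$ there is a constant $C$, equal to $0$ for all but finitely many $p$, such that
$$\big|G_t(z)-\log^+|z|\big|\leq\log^+\|t\|+C\qquad\text{and}\qquad\big|M(t)-\log^+\|t\|\big|\leq C.$$
\end{lemma}

\proof
By homogeneity, $G_t(z)\leq\log\max\{1,|z|,\|t\|\}+C$ for all $z$, and $G_t(z)\geq\log|z|-C$ when $|z|>e^C\max\{1,\|t\|\}$. This gives the first estimate and the upper bound on $M$. The critical values $f_t(c_i)$ are forms of degree $d$ in $t$ with rational coefficients. They vanish together only at $t=0$, since a polynomial whose only critical value is $0$ has a single root. By the Nullstellensatz, $\max_i|f_t(c_i)|\geq e^{-C}\|t\|^d$. Applying the lower bound on $G_t$ to the largest critical value gives the lower bound on $M$.
\qed

\subsection{Heights}\label{heights}
Let $h$ be the absolute logarithmic Weil height. For $t\in\cP_d(\Qbar)$, the {\em critical height} is
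$$\hcrit(t)=\sum_i\lim_{n\to\infty}d^{-n}h(f_t^n(c_i)).$$
Summing Lemma \ref{growth} over all places gives a constant $C=C(d)$ with
\begin{equation}\label{height bounds}
h(t)\leq\hcrit(t)+C,\qquad h(f_t^n(c_i))\leq d^n\,\hcrit(t)+h(t)+C.
\end{equation}
We say that $X$ {\em has small points} if it satisfies condition (2) of Theorem \ref{main1}.

A system of equations $f_t^{k_i}(c_i)=f_t^{l_i}(c_i)$ with $k_i>l_i$, one for each $i$, defines a variety over $\Q$ which is bounded by Lemma \ref{growth}, hence finite. So postcritically finite parameters are algebraic. They have critical height zero, and therefore (1) implies (2).

\subsection{B\"ottcher coordinates and twisting}\label{bottcher}
The B\"ottcher coordinate $\Phi_t(z)$ is holomorphic in $(t,z)$ on $\{G_t(z)>M(t)\}$, where it satisfies $\Phi_t\circ f_t=\Phi_t^d$ and $\log|\Phi_t|=G_t$. There is a radius $R_t=C\max\{1,\|t\|\}$ such that, for $|z|\geq R_t$,
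\begin{equation}\label{expansion}
\frac{\Phi_t(z)}{z}=1+\sum_{k\geq1}\frac{\varphi_k(t)}{z^k},\qquad\varphi_k\in\Q[t],\qquad\left|\frac{\Phi_t(z)}{z}-1\right|\leq\frac{R_t}{2|z|}.
\end{equation}
See \cite{BH} and \cite[Chapter 2]{FG:book}.

The flat coordinate on the basin is $w=\log\Phi_t$, continued as a primitive of $2\,\del G_t$. Twisting all the fundamental subannuli of \cite{DP} at the same rate is the shear $w\mapsto w+\sqrt{-1}\,s\Re w$. This explains our name for the condition $\Theta=0$. The proofs use only the formula \eqref{Theta}.

\subsection{Orbit closures}\label{closures}
Let $F$ be a map of $\A^n_{\overline K}$ given by a nonconstant polynomial in each coordinate. The Zariski closures of the tails of an orbit decrease, so they stabilize. The map $F$ is finite, and it permutes the components of the stable closure transitively. The closure of the orbit is therefore the union of a finite set with $V,F(V),\ldots,F^{l-1}(V)$, where $V$ is irreducible and $F^l(V)=V$. We call $V$ a {\em periodic component} of the orbit.

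The projections of $V$ and of $F(V)$ to any set of coordinates have the same dimension. Hence:

\begin{lemma}\label{matroid}
Let $V$ be a periodic component of the orbit of $(c_1,\ldots,c_{d-1})$ under $(f,\ldots,f)$. A collection of critical points is independent if and only if the corresponding coordinate functions are algebraically independent on $V$. \qed
\end{lemma}

As $r\geq1$, the polynomial $f$ is not conjugate over $\overline K$ to a polynomial with constant coefficients. In particular it is not conjugate to $z^d$ or to plus or minus a Chebyshev polynomial. For such $f$, Medvedev and Scanlon proved the following \cite[Proposition 2.21 and Theorem 2.30]{MS}.

\begin{theorem}[Medvedev--Scanlon]\label{MS}
\mbox{}
\begin{enumerate}
\item If $n\geq2$ and $V\subsetneq\A^n_{\overline K}$ is irreducible and periodic under $(f,\ldots,f)$, then its projection to some pair of coordinates is not dominant.
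\item An irreducible subvariety of $\A^n_{\overline K}\times\A^1_{\overline K}$ which is periodic under $(f,\ldots,f,\,y\mapsto y^d)$ is a product of subvarieties of the two factors.
\end{enumerate}
\end{theorem}

\subsection{Frames}\label{frames}
A {\em frame} is a choice of $r$ of the critical points. Given a frame, we renumber so that it is $c_1,\ldots,c_r$, and we write $c_0$ for any one of the remaining critical points. Let $\Xreg$ be the smooth locus of $X$, and set
$$\Omega=\{t\in\Xreg:\ G_1(t),\ldots,G_r(t)>0\ \text{ and }\ \del G_1\wedge\cdots\wedge\del G_r\neq0\text{ at }t\}.$$

\begin{lemma}\label{independent}
If $\Omega$ is nonempty, then the frame is independent.
\end{lemma}

\proof
Suppose a nonzero $Q\in\C[X][z_1,\ldots,z_r]$ vanishes on the orbit. The map $(G_1,\ldots,G_r)$ is a submersion on $\Omega$. So there is $t\in\Omega$ at which $Q_t\neq0$ and the numbers $G_j(t)$ are linearly independent over $\Q$. Since $\log|f_t^n(c_j)|=d^nG_j(t)+o(1)$, one monomial of $Q_t$ dominates all the others along the orbit. This is a contradiction.
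\qed

\bigskip\bigskip
\begin{center}\textsc{{\bf II. From small heights to twisting}}\end{center}
\nopagebreak

\section{Tangency to twisting}\label{sec:tangent}

In this section we prove:

\begin{theorem}\label{tangent}
If $X$ has small points, then $X$ is tangent to twisting.
\end{theorem}

\subsection{The Ronkin function of a hypersurface of small height}
Let $k\subset\C$ be a number field. Let $P\in k[z_0,\ldots,z_r]$ be absolutely irreducible and not a monomial. Assume that the algebraic points of height at most $B$ are Zariski dense in $\{P=0\}$.

The {\em Ronkin function} of $P$ is
$$\cN(x)=\frac1{(2\pi)^{r+1}}\int_{[0,2\pi]^{r+1}}\log\big|P(e^{x+\sqrt{-1}\,y})\big|\,dy,\qquad x\in\R^{r+1}.$$
It is convex. If $\alpha$ is a vertex of the Newton polytope of $P$, with coefficient $b_\alpha$, then $\cN(x)\geq\log|b_\alpha|+\langle\alpha,x\rangle$; see \cite{PR}. Let $s_P(x)=\max_\alpha\langle\alpha,x\rangle$ be the support function of the polytope.

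For a place $v$ of $k$, let $m_v(P)$ be the logarithmic Mahler measure of $P$ if $v$ is archimedean, and the logarithm of its Gauss norm otherwise. Put
$$m(P)=\sum_v\frac{[k_v:\Q_v]}{[k:\Q]}\,m_v(P).$$
This is the normalized height of the hypersurface $\{P=0\}$ in the torus \cite{DPh}. Zhang's inequality between the height and the essential minimum \cite[Theorem 1.10]{Zh} states that
\begin{equation}\label{zhang}
m(P)\leq(r+1)\,B\deg P.
\end{equation}

\begin{lemma}\label{homogeneous}
For all $x\in\R^{r+1}$,
$$0\leq\cN(0)+s_P(x)-\cN(x)\leq(r+1)\,[k:\Q]\,B\deg P.$$
\end{lemma}

\proof
The function $\tau\mapsto\cN(\tau x)$ is convex, and it is at most $\tau s_P(x)+O(1)$ as $\tau\to+\infty$. This gives the first inequality. For a vertex $\alpha$ we have $m_v(P)\geq\log|b_\alpha|_v$ at every place. By the product formula, $m(P)$ is the weighted sum of these nonnegative differences. The term at the given embedding of $k$ yields $\cN(0)-\log|b_\alpha|\leq[k:\Q]\,m(P)$. Now choose $\alpha$ with $\langle\alpha,x\rangle=s_P(x)$ and apply \eqref{zhang}.
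\qed

\subsection{The defect of tangency}
Let $Z_P$ be the hypersurface $\{P(e^w)=0\}$ in $(\C/2\pi\sqrt{-1}\,\Z)^{r+1}$, with the Euclidean metric, and write $w=x+\sqrt{-1}\,y$. At a smooth point of $Z_P$, let $\nu$ be a complex linear form of norm one vanishing on the tangent space. Then $|\nu(x)|$ is the distance from the twisting vector $\sqrt{-1}\,x$ to that space.

\begin{lemma}\label{defect}
Let $\chi\geq0$ be a smooth function with compact support on $\R^{r+1}$. There is a constant $C$, depending only on $\chi$, $r$ and $[k:\Q]$, such that for all $D>0$,
$$\int_{Z_P}\chi(x/D)\,|\nu(x)|^2\,d\mathrm{vol}\;\leq\;C\,B\,D^{r+1}\deg P.$$
\end{lemma}

\proof
By the Poincar\'e--Lelong formula, the distribution
$$\sum_{i,j}x_ix_j\,\frac{\del^2}{\del w_i\,\del\bar w_j}\log|P(e^w)|$$
is a fixed positive multiple of the measure $|\nu(x)|^2\,d\mathrm{vol}$ on $Z_P$. The operator here equals $\frac14\sum x_ix_j(\del_{x_i}\del_{x_j}+\del_{y_i}\del_{y_j})$. The test function $\chi(x/D)$ does not depend on $y$. So the integral in the lemma is a fixed multiple of
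$$\langle\mathcal L\cN,\ \chi(\cdot/D)\rangle,\qquad\text{where }\ \mathcal L=\sum_{i,j}x_ix_j\,\del_{x_i}\del_{x_j}.$$
We have $\mathcal L=\mathcal E(\mathcal E-1)$ for the Euler operator $\mathcal E=\sum x_i\del_{x_i}$. Thus $\mathcal L$ annihilates constants and the homogeneous function $s_P$, and it commutes with dilations. Denoting its adjoint by $\mathcal L^*$, we obtain
$$\langle\mathcal L\cN,\ \chi(\cdot/D)\rangle=\int_{\R^{r+1}}\big(\cN(x)-\cN(0)-s_P(x)\big)\,(\mathcal L^*\chi)(x/D)\,dx.$$
The bound follows from Lemma \ref{homogeneous}.
\qed

\subsection{Proof of Theorem \ref{tangent}}
Let $k$ be a number field over which $X$ is defined. Label any $r+1$ of the critical points as $c_0,\ldots,c_r$, and put $\mathbf G=(G_0,\ldots,G_r)$. Suppose they all escape at a smooth point where $\Theta\neq0$. Choose a small coordinate ball $U$ about this point, so that on a neighborhood of $\overline U$ the $G_i$ are positive and
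$$\det(\mathbf G,\del_1\mathbf G,\ldots,\del_r\mathbf G)\neq0.$$
Here $\del_1,\ldots,\del_r$ are the holomorphic partial derivatives.

Let $D=d^n$, and consider
$$\alpha_n:X\to\A^{r+1},\qquad\alpha_n(t)=(f_t^n(c_0),\ldots,f_t^n(c_r)).$$
For large $n$, it has a holomorphic logarithm $w^{(n)}$ near $\overline U$. The pluriharmonic maps $D^{-1}\Re w^{(n)}$ converge uniformly to $\mathbf G$ there, and hence $D^{-1}\del_jw^{(n)}\to2\,\del_j\mathbf G$ on $\overline U$. In particular $\alpha_n$ is an immersion on $U$. The closure of $\alpha_n(X)$ is therefore an irreducible hypersurface $\{P_n=0\}$, defined over $k$, and it is not a coordinate hyperplane. Let $e_n$ be the degree of $\alpha_n$ onto its image.

The coordinates of $\alpha_n$ have degree at most $D$ in $t$. Applying B\'ezout's theorem to the preimage of a general line gives
$$e_n\deg P_n\leq D^r\deg X.$$
The points with $\hcrit(t)<1/D$ are Zariski dense in $X$. By \eqref{height bounds}, their images under $\alpha_n$ have height at most a constant $B$ {\em which does not depend on $n$}.

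Choose $\chi$ equal to $1$ near $\mathbf G(\overline U)$. By Lemma \ref{defect},
\begin{equation}\label{upper}
e_n\int_{Z_{P_n}}\chi(x/D)\,|\nu(x)|^2\,d\mathrm{vol}=O(D^{2r+1}).
\end{equation}
On the other hand, almost every point of $Z_{P_n}$ has at most $e_n$ preimages under $w^{(n)}:U\to Z_{P_n}$. The volume form pulls back with density $|\del_1w^{(n)}\wedge\cdots\wedge\del_rw^{(n)}|^2$. So for large $n$ the left side of \eq\eqref{upper} is at least
$$\int_U\big|\det(\Re w^{(n)},\del_1w^{(n)},\ldots,\del_rw^{(n)})\big|^2\;\sim\;4^rD^{2r+2}\int_U\big|\det(\mathbf G,\del_1\mathbf G,\ldots,\del_r\mathbf G)\big|^2.$$
The last integral is positive, and this contradicts \eqref{upper}.
\qed

\bigskip\bigskip
\begin{center}\textsc{{\bf III. From twisting to orbit relations}}\end{center}
\nopagebreak

\section{Twist periods}\label{sec:periods}

No arithmetic hypothesis is needed in Part III. We fix a frame and one further critical point $c_0$. In this section we show that tangency to twisting gives a multiplicative relation, and that the relation persists along arcs going to infinity in $X$.

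\begin{theorem}\label{arcs}
Suppose that $X$ is tangent to twisting and that $c_0$ escapes at some point of $\Omega$. Then there are an integer $N\geq1$, a nonzero $m\in\Z^{r+1}$ and $\zeta\in\C^*$ with the following property, where $a_i=f^N(c_i)$.

For every $\theta\in(S^1)^r$ there are a map $u\mapsto t(u)\in X$, holomorphic for large $|u|$ and meromorphic at $\infty$, and numbers $p_0,\ldots,p_r>2\kappa>0$, with $p_1,\ldots,p_r$ integers, such that along this map:
\begin{enumerate}
\item $\|t\|=O(|u|^\kappa)$, and $|a_i|\sim|u|^{p_i}$ for $0\leq i\leq r$;
\item $a_j\sim\theta_ju^{p_j}$ for $1\leq j\leq r$;
\item $\prod_{i=0}^r\Phi_t(a_i)^{m_i}=\zeta$.
\end{enumerate}
\end{theorem}

\subsection{Linearity}
Let $\widetilde X$ be the normalization of $X$. It is an affine variety, finite over $X$, and it contains $\Xreg$. Every connected open subset of $\widetilde X$ has connected and dense smooth locus. Write $\mathbf g=(G_1,\ldots,G_r)$.

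Given $t_0\in\Omega$, let $I$ index the critical points which escape at $t_0$. Let $W$ be the connected component of $\{t\in\widetilde X:G_i(t)>0\text{ for all }i\in I\}$ containing $t_0$.

\begin{lemma}\label{linear}
If $X$ is tangent to twisting, then for each $i\in I$ there is a real linear form $\ell_i$ on $\R^r$ such that $G_i=\ell_i\circ\mathbf g$ on $W$.
\end{lemma}

\proof
This is trivial for the members of the frame. For any other $i\in I$, choose holomorphic coordinates $w_1,\ldots,w_r$ near $t_0$ with $\Re w_j=G_j$, and write $G_i=\Re F$ with $F$ holomorphic. The equation $\Theta=0$ reads
$$\Re F=\sum_{j=1}^r\frac{\del F}{\del w_j}\,\Re w_j.$$
Differentiating with respect to $\bar w_j$ shows that $\del F/\del w_j$ equals its complex conjugate. It is therefore a real constant. This proves the identity near $t_0$. Both sides are pluriharmonic, so it holds on $W$.
\qed

\subsection{A covering of a torus bundle}
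Assume now the hypotheses of Theorem \ref{arcs}. Among the points of $\Omega$ where $c_0$ escapes, choose $t_0$ so that $I$ is as large as possible. The form $\del G_1\wedge\cdots\wedge\del G_r$ is holomorphic and not identically zero on the smooth locus of $W$, so $\Omega\cap W$ is dense in $W$. By maximality and continuity, $G_i=0$ on $W$ for $i\notin I$. Put $\ell_i=0$ for these $i$. Then $G_i=\ell_i\circ\mathbf g$ on $W$ for every critical point.

Choose $N$ so large that $\mathbf g(t_0)$ lies in the open convex cone
$$\Gamma=\{x\in\R^r:\ \ell_i(x)>0\ \text{ and }\ d^N\ell_i(x)>2\ell_k(x)\ \text{ for all $i\in I$ and all $k$}\}.$$
Let $W'$ be the component of $W\cap\mathbf g^{-1}(\Gamma)$ containing $t_0$. On $W'$ we have $G_t(a_i)>2M(t)$ for $i\in I$, so the functions $z_i=\Phi_t(a_i)$ are holomorphic and nowhere zero. Let
$$\cR=\{z\in(\C^*)^r:(\log|z_1|,\ldots,\log|z_r|)\in\Gamma\}.$$

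\begin{lemma}\label{covering}
The map $\mathbf z=(z_1,\ldots,z_r):W'\to\cR$ is a finite branched covering. There are a nonzero $m\in\Z^{r+1}$ and $\zeta\in\C^*$ such that $\prod_{i=0}^rz_i^{m_i}=\zeta$ on $W'$.
\end{lemma}

\proof
Over a compact subset of $\cR$ all the escape rates are bounded, so $\|t\|$ is bounded by Lemma \ref{growth}. At any limit point in $\widetilde X$ of the preimage of this compact set, we still have $\mathbf g\in\Gamma$ and $G_i>0$ for $i\in I$. The limit point therefore lies in $W'$. Thus $\mathbf z$ is proper. Its fibers are compact analytic subsets of an affine variety, so they are finite. Since $W'$ and $\cR$ are connected, normal and of dimension $r$, the map is a branched covering, of some degree $e$.

Write $\ell_0(x)=\sum\lambda_jx_j$, so that $|z_0|=\prod|z_j|^{\lambda_j}$. The product of the values of $z_0$ over the fibers of $\mathbf z$ is a holomorphic function on $\cR$ of modulus $\prod|z_j|^{e\lambda_j}$. Its winding number around the $j$-th coordinate circle is $e\lambda_j$, which is therefore an integer. The holomorphic function $z_0^e\prod z_j^{-e\lambda_j}$ has modulus one on $W'$, so it is constant.
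\qed

\medskip
In the language of \cite{DP}, the level sets of the escape rates in $W'$ are finite covers of a torus. The exponents $\lambda_j$ are rational because the twist periods form a lattice.

\subsection{Proof of Theorem \ref{arcs}}
Take $N$, $m$ and $\zeta$ as above, and an integer vector $p=(p_1,\ldots,p_r)\in\Gamma$. Given $\theta$, consider
$$\{(t,u)\in W'\times\{|u|>1\}:\ \mathbf z(t)=(\theta_1u^{p_1},\ldots,\theta_ru^{p_r})\}.$$
By Lemma \ref{covering}, this analytic set is proper, finite and surjective over $\{|u|>1\}$. Its image $Y$ in $X\times\{|u|>1\}$ is a closed analytic set with the same properties. Put $p_0=\ell_0(p)$ and $\kappa=d^{-N}\max_k\ell_k(p)$. On $Y$ we have
$$M(t)=\kappa\log|u|,\qquad G_t(a_i)=p_i\log|u|,\qquad p_i>2\kappa>0\quad(0\leq i\leq r).$$
Lemma \ref{growth} gives $\|t\|=O(|u|^\kappa)$ on $Y$.

Take an irreducible component of $Y$ of dimension one. The symmetric functions of any linear form in $t$, taken over the fibers of this component, are holomorphic in $u$ and of polynomial growth. So they are meromorphic at $\infty$. The discriminant of a general linear form then has no zeros for large $|u|$, and the component is unbranched there. Replacing $u$ by a power, and multiplying $\kappa$ and the $p_i$ accordingly, we obtain a section $t(u)$ which is meromorphic at $\infty$.

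Property (3) holds by Lemma \ref{covering}. By Lemma \ref{growth}, $\log^+|a_i|\geq(p_i-\kappa)\log|u|-O(1)$, so $|a_i|/R_t\to\infty$. Then \eqref{expansion} gives $a_i\sim\Phi_t(a_i)$, which proves (1) and (2).
\qed

\section{Algebraic relations}\label{sec:mahler}

The relation of Theorem \ref{arcs} is transcendental. In this section we deduce an algebraic one.

\begin{theorem}\label{dependent}
Suppose that $X$ is tangent to twisting and that $c_0$ escapes at some point of $\Omega$. Then $c_0,c_1,\ldots,c_r$ are dependent on $X$.
\end{theorem}

\subsection{A place at infinity}
Take $N$, $m$ and $\zeta$ from Theorem \ref{arcs}. If $\zeta$ is a root of unity, we replace $m$ by a multiple so that $\zeta=1$. Let $k\subset\C$ be a countable algebraically closed field which contains $\zeta$ and over which $X$ is defined. Choose $\theta_1,\ldots,\theta_r\in S^1$ algebraically independent over $k$, and let $t(u)$ be the corresponding arc.

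For $q\in k[X]$, let $\deg q$ be the least degree of a polynomial in $t$ representing $q$. Let $\delta(q)$ be the exponent of the leading term of $q(t(u))$ at $u=\infty$.

\begin{lemma}\label{liouville}
There is a constant $C_0$ such that every nonzero $q\in k[X]$ satisfies $q(t(u))\not\equiv0$ and $\delta(q)\geq-C_0\deg q$.
\end{lemma}

\proof
Let $\beta\in k[z_1,\ldots,z_r]$ be nonzero, and give $z_j$ the weight $p_j$. The part of $\beta$ of highest weight does not vanish at $\theta$. By Theorem \ref{arcs}(2), the function $\beta(a_1,\ldots,a_r)$ is nonzero on the arc, and it has $\delta\geq0$. So $a_1,\ldots,a_r$ are algebraically independent over $k$, even after restriction to the arc. As $k[X]$ is a domain of dimension $r$, restriction to the arc is injective. Thus $-\delta$ is a valuation on $k(X)$, trivial on $k$.

The extension $k(X)/k(a_1,\ldots,a_r)$ is finite. Extend $\delta$ to its normal closure. Choose a nonzero $\beta\in k[a_1,\ldots,a_r]$ whose product with each coordinate of $t$ is integral over $k[a_1,\ldots,a_r]$. Then $q'=\beta^{\deg q}q$ is integral. Its norm is a nonzero element of $k[a_1,\ldots,a_r]$, so the norm has $\delta\geq0$. Every conjugate of $q'$ has $\delta\leq C\deg q$, where $C$ depends only on $\beta$ and on the conjugates of the coordinates of $t$. It follows that $\delta(q')\geq-C'\deg q$, and the lemma is proved.
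\qed

\subsection{An auxiliary polynomial}
In variables $x=(x_0,\ldots,x_r)$, define
$$\Psi_t(x)=\prod_{i=0}^r\big(x_i\,\Phi_t(1/x_i)\big)^{m_i}.$$
By \eqref{expansion}, this is a power series with coefficients in $k[X]$ and constant term $1$. It converges and is bounded by $2^{|m|}$ on the polydisk $\{|x_i|\leq1/R_t\}$, where $|m|=\sum|m_i|$.

\begin{lemma}\label{auxiliary}
For every integer $L\geq1$ there is $Q\in k[X][x,y]$, of degree at most $L$ in each of the variables $x_0,\ldots,x_r,y$, with the following properties. The Laurent polynomial $Q(x,x^m)$ is not zero, and the series $Q(x,\Psi(x))$ has no term of total degree less than
$$S=L^{1+1/(r+1)}-1-|m|L.$$
\end{lemma}

\proof
Put $S_0=\lfloor L^{1+1/(r+1)}\rfloor$. The vanishing of all terms of degree less than $S_0$ imposes at most $S_0^{r+1}\leq L^{r+2}$ linear conditions on $(L+1)^{r+2}$ coefficients in $k(X)$. So there is a nonzero solution.

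Write $m=m^+-m^-$, where $m^\pm\geq0$ have disjoint supports. Divide the solution by the highest possible power of the irreducible polynomial $x^{m^-}y-x^{m^+}$. The exponent is at most $L$, and the quotient does not vanish identically on $y=x^m$. Since $m\neq0$ and $\Psi(0)=1$, the series $x^{m^-}\Psi-x^{m^+}$ is nonzero and has order at most $|m|$. The division therefore lowers the order of vanishing by at most $|m|L$. Finally, clear denominators.
\qed

\subsection{Proof of Theorem \ref{dependent}}
Let $L$ be large, and take $Q$ and $S$ from Lemma \ref{auxiliary}. Below, $C$ denotes constants independent of $L$ and $n$, and $C_Q$ denotes constants independent of $n$. Put
$$x^{(n)}=\big(1/f^n(a_0),\ldots,1/f^n(a_r)\big),\qquad\gamma_n=Q\big(x^{(n)},\ \zeta^{d^n}(x^{(n)})^m\big)\in k(X).$$
Along the arc, Theorem \ref{arcs}(3) and the functional equation of $\Phi_t$ give
$$\Psi_t(x^{(n)})=\zeta^{d^n}(x^{(n)})^m.$$
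So $\gamma_n$ is the value at $x^{(n)}$ of the function $Q(x,\Psi_t(x))$. This function is $O(|u|^{C_Q})$ on the polydisk of radius $1/R_t$, and it vanishes to order at least $S$ at the center. For fixed $n$ and $u\to\infty$, Theorem \ref{arcs}(1) gives
$$R_t\,\|x^{(n)}\|=O(|u|^{\kappa-2\kappa d^n})=O(|u|^{-\kappa d^n}).$$
By the Schwarz lemma, $\delta(\gamma_n)\leq C_Q-\kappa Sd^n$.

The element
$$q_n=\gamma_n\prod_{i=0}^rf^n(a_i)^{L(1+|m_i|)}$$
lies in $k[X]$, and it satisfies
$$\deg q_n\leq C_Q+CLd^n,\qquad\delta(q_n)\leq C_Q+CLd^n-\kappa Sd^n.$$
Since $S/L\to\infty$, we may fix $L$ with $\kappa S>(1+C_0)CL$. Lemma \ref{liouville} then forces $q_n=0$, and so $\gamma_n=0$, for all large $n$.

If $\zeta=1$, the nonzero Laurent polynomial $Q(x,x^m)$ vanishes at $x^{(n)}$ for all large $n$. So the orbit of $(c_0,\ldots,c_r)$ is not Zariski dense.

Otherwise $\zeta$ is not a root of unity. The Laurent polynomial $Q(x,yx^m)$ is nonzero, and it vanishes at $(x^{(n)},\zeta^{d^n})$ for all large $n$. Hence a periodic component of the orbit of $(a_0,\ldots,a_r,\zeta)$ under $(f,\ldots,f,y\mapsto y^d)$ is a proper subvariety of $\A^{r+1}\times\A^1$. By Theorem \ref{MS}(2), it is a product $V\times V'$. As $\zeta$ has infinite orbit, $V'=\A^1$. So $V\neq\A^{r+1}$, and again the critical points are dependent.
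\qed

\bigskip\bigskip
\begin{center}\textsc{{\bf IV. Simultaneous escape and the classification}}\end{center}
\nopagebreak

\section{Making critical points escape together}\label{sec:escape}

Let $T_i=dd^cG_i$ be the bifurcation current of $c_i$ on $\Xreg$. A frame is {\em nondegenerate} if the measure $T_1\wedge\cdots\wedge T_r$ is not zero. In this section we prove:

\begin{theorem}\label{escape}
\mbox{}
\begin{enumerate}
\item Every $X$ has a nondegenerate frame, and $\Omega$ is nonempty for every such frame.
\item Suppose that $X$ has small points and that the frame is nondegenerate. Then every other critical point is preperiodic on $X$ or escapes at some point of $\Omega$.
\end{enumerate}
\end{theorem}

\subsection{Facts about bifurcation currents}\label{facts}
We use three known results.
\begin{itemize}
\item[(A)] If $T_i=0$ on $\Xreg$, then $c_i$ is preperiodic on $X$ \cite[Theorem 2.5]{DF}.
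\item[(B)] The support of $T_1\wedge\cdots\wedge T_r$ is the closure of the set of {\em transversely prerepelling} parameters \cite[Theorem 0.1]{Du}. These are the points $y\in\Xreg$ for which there are an integer $k\geq1$ and repelling periodic points $\pi_j(t)$, holomorphic near $y$, such that the functions $f_t^k(c_j)-\pi_j(t)$, $1\leq j\leq r$, are local coordinates centered at $y$.
\item[(C)] Let $X$ be defined over a number field, and let $t_n\in\Xreg(\Qbar)$ be a sequence with $\hcrit(t_n)\to0$ which eventually leaves every proper subvariety. For any nondegenerate frame, the Galois orbits of the $t_n$ equidistribute with respect to the probability measure proportional to $T_1\wedge\cdots\wedge T_r$. This is the equidistribution theorem of Yuan and Zhang \cite[Theorem 6.2.3]{YZ} and Gauthier \cite{Ga}, applied to the graph of $(c_1,\ldots,c_r)$ in $\Xreg\times(\mathbb P^1)^r$.
\end{itemize}
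By (C), if $X$ has small points then the measures of any two nondegenerate frames are proportional.

\subsection{Masses}
The first part of the following argument is close to \cite{GV}.

\begin{lemma}\label{exchange}
Every $X$ has a nondegenerate frame. If $c_1,\ldots,c_r$ is one and $T_0\neq0$, then replacing some $c_j$ by $c_0$ gives another.
\end{lemma}

\proof
On $\cP_d$, with the Euclidean norm, put
$$\Lambda=1+\tfrac12\log(1+|t|^2),\qquad\omega=dd^c\Lambda,\qquad G_i^n=\tfrac12d^{-n}\log\big(1+|f_t^n(c_i)|^2\big).$$
We normalize $dd^c$ so that $\omega$ has mass one on a line. By Lemma \ref{growth},
\begin{equation}\label{approx}
|G_i^n-G_i|\leq Cd^{-n}\Lambda,\qquad0\leq G_i\leq C\Lambda,\qquad\textstyle\sum_iG_i\geq\Lambda-C.
\end{equation}

Let $\Sigma$ be a closed positive current of bidimension $(1,1)$ on $\cP_d$. Let $v$ and $v'$ be continuous plurisubharmonic functions with $v'-v\to+\infty$ at infinity. Then
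$$\int dd^cv\wedge\Sigma\leq\int dd^cv'\wedge\Sigma.$$
Indeed, for large $A$ the function $\max\{v+A,v'\}$ equals $v+A$ on a given ball and equals $v'$ near infinity, and Stokes' theorem applies.

Apply this inequality one factor at a time to $r$-fold products on $X$, adding small multiples of $\Lambda$ and using \eqref{approx}. We find that every product of the currents $\omega$ and $T_i$ has finite mass. This mass is the limit of the masses obtained on replacing each $G_i$ by $G_i^n$. We also find that $(\sum_iT_i)^r$ has mass at least $2^{-r}\deg X$. The potentials are continuous, so none of these measures charges the singular locus. Finally $T_i\wedge T_i=0$, because $(dd^cG_i^n)^2=0$. Expanding $(\sum_iT_i)^r$ gives a nondegenerate frame.

For the second statement, take a smooth projective model of $X$ on which the inclusion in $\mathbb P^{d-1}$ and the maps $f^n(c_i)$ to $\mathbb P^1$ are morphisms. Let $H$ be the hyperplane class, let $L_i$ be $d^{-n}$ times the class of a fiber of $f^n(c_i)$, and put $L=L_1+\cdots+L_r$. These classes are nef, and their intersection numbers are the masses formed with $\omega$ and the $dd^cG_i^n$. As $n\to\infty$, the number $L^r$ has a positive limit and $L^{r-1}\cdot H$ is bounded. So there is $\eps>0$ with $L^r>r\eps\,L^{r-1}\cdot H$ for all large $n$. By Siu's criterion \cite[Theorem 2.2.15]{La}, the class $L-\eps H$ is big. Its product with any $r-1$ nef classes is nonnegative, and therefore
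$$L_0\cdot L^{r-1}\geq\eps^{r-1}\,L_0\cdot H^{r-1}.$$
In the limit,
$$\int T_0\wedge(T_1+\cdots+T_r)^{r-1}\geq\eps^{r-1}\int T_0\wedge\omega^{r-1}>0.$$
Expanding the left side proves the lemma.
\qed

\subsection{Restriction to a curve}\label{restriction}
Fix a nondegenerate frame and a transversely prerepelling parameter $y$, with $k$ and $\pi_j$ as in (B). Let $q$ be a common period of the $\pi_j$, and let $\rho_j(t)$ be the multiplier of $f_t^q$ at $\pi_j(t)$. Let $\psi_{j,t}:\C\to\C$ be the linearizing map, so that
$$\psi_{j,t}(0)=\pi_j(t),\qquad\psi_{j,t}'(0)=1,\qquad f_t^q(\psi_{j,t}(\sigma))=\psi_{j,t}(\rho_j(t)\sigma).$$
It depends holomorphically on $t$. The equations $\psi_{j,t}(s_j)=f_t^k(c_j)$ define local coordinates $s_1,\ldots,s_r$ centered at $y$. Putting $g_j(t,\sigma)=G_t(\psi_{j,t}(\sigma))$, we have for all $n\geq0$
\begin{equation}\label{scaling}
d^{k+qn}G_j(t)=g_j\big(t,\ \rho_j(t)^ns_j\big).
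\end{equation}
The nonnegative function $g_j(t,\cdot)$ vanishes at $0$, but not on a neighborhood of $0$. In particular it is not harmonic near $0$.

Let $Y$ be a small disk about $y$ in the curve $\{s_2=\cdots=s_r=0\}$, with coordinate $s=s_1$. Set $\rho=\rho_1(y)$. Since $n|\rho|^{-n}\to0$, equation \eqref{scaling} gives
\begin{equation}\label{limit on Y}
d^{k+qn}\,G_1|_Y(\rho^{-n}\sigma)\longrightarrow g_1(y,\sigma)
\end{equation}
locally uniformly in $\sigma$. Thus $G_1|_Y$ vanishes at $y$ and is positive at points arbitrarily close to $y$.

\begin{lemma}\label{slice}
\mbox{}
\begin{enumerate}
\item Every point of $Y$ where $G_1>0$ lies in the closure of $\Omega$.
\item If $T_0\wedge T_2\wedge\cdots\wedge T_r=\lambda\,T_1\wedge T_2\wedge\cdots\wedge T_r$ for a constant $\lambda$, then $\lambda G_1-G_0$ is harmonic on $Y$.
\end{enumerate}
\end{lemma}

\proof
For $s\in Y$ and $\sigma=(\sigma_2,\ldots,\sigma_r)$ in the unit polydisk, let $\phi_n(s,\sigma)$ be the point with coordinates
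$$\big(s,\ \rho_2(s)^{-n}\sigma_2,\ \ldots,\ \rho_r(s)^{-n}\sigma_r\big).$$
For large $n$, the map $\phi_n$ is biholomorphic onto its image. The point $\phi_n(s,\sigma)$ tends to $s$ exponentially fast, so $\rho_j(\phi_n(s,\sigma))^n/\rho_j(s)^n\to1$. By continuity and \eqref{scaling}, we have locally uniform limits
\begin{equation}\label{limits}
G_0\circ\phi_n\to G_0(s),\qquad G_1\circ\phi_n\to G_1(s),\qquad d^{k+qn}G_j\circ\phi_n\to g_j(s,\sigma_j)\quad(j\geq2).
\end{equation}

(1) Since $Y$ is connected and $G_1(y)=0$, the harmonic function $G_1$ is nonconstant on each component of $Y\cap\{G_1>0\}$. So it suffices to treat a point $s$ where $G_1>0$ and $\del_sG_1\neq0$. Choose each $\sigma_j$ so that $g_j>0$ and $\del_\sigma g_j\neq0$ at $(s,\sigma_j)$. Near $(s,\sigma)$, the functions in \eqref{limits} with indices $1,\ldots,r$ are positive for large $n$. They are then pluriharmonic, so their derivatives converge. The limiting matrix of holomorphic derivatives is triangular and invertible. Hence $\phi_n(s,\sigma)\in\Omega$ for large $n$.

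(2) Pull the identity back by $\phi_n$, and multiply it by $d^{(k+qn)(r-1)}$. Products of currents are continuous under locally uniform convergence of their potentials, so
$$dd^c(\lambda G_1-G_0)(s)\wedge dd^cg_2(s,\sigma_2)\wedge\cdots\wedge dd^cg_r(s,\sigma_r)=0.$$
Test against $\chi(s)\prod_j\eta(\sigma_j)$, where $\chi$ is any test function on $Y$ and $\eta\geq0$ is a test function on the unit disk with $\eta(0)>0$. The first factor is a multiple of $ds\wedge d\bar s$, and so
$$\int_Y\chi\,\mu\;dd^c(\lambda G_1-G_0)=0,\qquad\text{where }\ \mu(s)=\prod_{j=2}^r\int g_j(s,\cdot)\,dd^c\eta.$$
For smooth potentials this step is Fubini's theorem, and the general case follows by uniform approximation. The function $\mu$ is continuous. It is positive because $g_j(s,\cdot)$ is subharmonic and not harmonic near $0$. Therefore the measure $dd^c(\lambda G_1-G_0)$ vanishes on $Y$.
\qed

\subsection{Proof of Theorem \ref{escape}}
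Statement (1) follows from Lemmas \ref{exchange} and \ref{slice}(1).

For (2), suppose that $c_0$ is not preperiodic on $X$ and that $G_0=0$ on $\Omega$. By (A), $T_0\neq0$. By Lemma \ref{exchange}, we may renumber the frame so that $c_0,c_2,\ldots,c_r$ is also nondegenerate. By (C), the hypothesis of Lemma \ref{slice}(2) holds with some $\lambda>0$. So $v=G_1-G_0/\lambda$ is harmonic on $Y$. By Lemma \ref{slice}(1), we have $G_0G_1=0$ on $Y$. Consequently
$$G_1|_Y=\max\{v,0\}.$$

It follows that $v(y)=0$ and that $v$ is not constant. Write $v(s)=\Re(as^l)+O(|s|^{l+1})$, with $a\neq0$ and $l\geq1$, and put $b_n=d^{k+qn}a\rho^{-ln}$. On compact sets, the left side of \eqref{limit on Y} is
$$\max\{\Re(b_n\sigma^l),0\}+o(|b_n|).$$
Taking the supremum over the unit disk shows that $|b_n|$ has a finite positive limit. If $b_\infty$ is a limit point of the $b_n$, then
$$g_1(y,\sigma)=\max\{\Re(b_\infty\sigma^l),0\}.$$

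The Julia set $J$ of $f_y$ is the boundary of $\{G_y>0\}$. So near $\pi=\pi_1(y)$ it consists of $2l$ analytic arcs issuing from $\pi$. In particular, $J$ is a smooth curve at every nearby point other than $\pi$.

Now the critical point $c_1$ lies in $J$, since $f_y^k(c_1)=\pi$. Its backward orbit is dense in the perfect set $J$, so it contains a point $z\neq\pi$ as close to $\pi$ as we like. Some iterate of $f_y$ sends $z$ to $\pi$ with local degree at least $2$. As $J$ is completely invariant, it has at least $4l$ branches at $z$. This is a contradiction.
\qed

\section{The special subvarieties}\label{sec:proofs}

We now assemble the proofs of the theorems of the Introduction, and we illustrate them with an example.

\subsection{Proof of Theorem \ref{main1}}
Fix a nondegenerate frame. It is independent, by Theorem \ref{escape}(1) and Lemma \ref{independent}. Let $V$ be as in Lemma \ref{matroid}, so that condition (3) says that $\dim V\leq r$. We saw in \S\ref{heights} that (1) implies (2).

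Assume (2). By Theorem \ref{tangent}, $X$ is tangent to twisting. Let $c_0$ be a critical point outside the frame. By Theorem \ref{escape}(2), it is preperiodic on $X$ or it escapes at a point of $\Omega$. In the first case $c_0,\ldots,c_r$ are clearly dependent, and in the second they are dependent by Theorem \ref{dependent}. By Lemma \ref{matroid}, every coordinate function on $V$ is then algebraic over the first $r$. So $\dim V=r$, which is (3).

Assume (3), and let $c_0$ be outside the frame. By Theorem \ref{MS}(1), some pair among $c_0,\ldots,c_r$ is dependent. The frame is independent, so the pair includes $c_0$. Thus (4) holds for our frame. Conversely, (4) implies (3) by Lemma \ref{matroid}.

It remains to deduce (1) from (3). This is DeMarco's theorem \cite{De}, and we include a short proof. Let $c_0$ be outside the frame and not preperiodic on $X$. As just shown, $(c_0,c_j)$ is dependent for some $j\leq r$. Neither point is preperiodic, so a tail of their joint orbit lies on a curve $Q(z,z')=0$ over $K$ with no horizontal or vertical component. The coefficients of $Q$ as a polynomial in $z$ have no common root $z'$. This remains true of $Q_t$ for all $t$ in a nonempty Zariski open subset of $X$. For such $t$, if $c_j$ has finite orbit then so does $c_0$.

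Hence, on a nonempty Zariski open set, every transversely prerepelling parameter is postcritically finite. These parameters are Zariski dense by (B), because $T_1\wedge\cdots\wedge T_r$ gives no mass to proper subvarieties.
\qed

\subsection{Proof of Theorem \ref{main2}}\label{proof2}
The first statement follows from Theorem \ref{tangent}. For the second, take a point of $X$ in the shift locus. For large $N$ it lies in the open set where $d^NG_i>M$ for all $i$. On this set the map
$$t\mapsto\big(\Phi_t(f_t^N(c_i))\big)_{1\leq i\leq d-1}$$
is holomorphic. It determines all the escape rates, so its fibers are compact by Lemma \ref{growth}, and hence finite. It therefore has rank $r$ on a dense subset of the part of $\Xreg$ where it is defined. At a point of this subset, all the critical points escape and the point lies in $\Omega$ for some frame.

That frame is independent by Lemma \ref{independent}. By Theorem \ref{dependent}, it becomes dependent when any other critical point is added. So $\dim V=r$, and $X$ is special.
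\qed

\subsection{Example: polynomials fixing their barycenter}
Let $X$ be the hyperplane $\{b=0\}$, on which $f_t$ fixes the barycenter $0$ of its critical points. In degree $3$ these polynomials are odd. The two critical orbits are then negatives of each other, and $X$ is special.

In every degree $d\geq4$, the hyperplane $X$ is not special. To see this, let $v_i(t)=f_t(c_i)$, and choose a small ball $U\subset X$ on whose closure no $v_i$ vanishes. By homogeneity and \eqref{expansion},
$$G_i(\tau t)=\log\tau+\tfrac1d\log|v_i(t)|+o(1)\qquad(t\in U,\ \tau\to+\infty).$$
For large $\tau_0$, the union of the sets $\tau U$ with $\tau>\tau_0$ is a connected open subset of $X$ in the shift locus. If $X$ were special, then \S\ref{proof2} and Lemma \ref{linear} would give a nontrivial relation $\sum\lambda_iG_i=0$ on this set. Letting $\tau\to\infty$, we would get $\sum\lambda_i\log|v_i|=0$ on $U$, and hence on all of $X$ away from the zeros of the $v_i$. But $z^d-z^2$ belongs to $X$, and exactly one of its critical values vanishes. Approaching this polynomial, with each of its markings, gives $\lambda_i=0$ for every $i$.

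By Theorem \ref{main1}, there is therefore an $\eps>0$ such that the polynomials in $X$ of critical height less than $\eps$ lie in a proper subvariety. In particular this is true of the postcritically finite ones.

\end{document}
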